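\documentclass[12pt]{article}

\usepackage{amsmath,amsfonts,amsthm}
\usepackage[round]{natbib}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\mathbf{E}}
\newcommand{\E}[1]{\mathbf{E}\left\{#1\right\}}
\newcommand{\p}[1]{\mathbf{P}\left\{#1\right\}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{Ballot theorems for random walks with long memory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a ballot theorem for random walks whose steps form a stationary moving average with Hurst index $H\neq 1/2$. Given that such a walk travels from $x$ to $y$ in $n$ steps, where $0\le x,y=O(n^H)$, it stays positive with probability of order $((1+x)(1+y))^{(1-H)/H}/n^{2-2H}$. For $H>1/2$ the underlying noise need only have mean zero and positive, finite variance. As a consequence, the first passage time below zero equals $n$ with probability of order $n^{H-2}$. Examples show that neither the moment hypotheses nor the restriction on the endpoints can be dropped.
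\end{abstract}

\section{Introduction}\label{sec:intro}

If $n$ ballots are counted in random order and the winner's margin is $k$, then the winner is ahead at every stage with probability $k/n$. This is the theorem of \citet{bertrand}. \citet{abr} showed that its order of magnitude is universal: for any walk $S$ with independent, identically distributed steps of mean zero and positive, finite variance,
\begin{equation}\label{eq:classical}
\p{S_i>0~\forall~0<i<n \mid S_n\approx k}\asymp \frac kn \qquad\text{for } 1\le k=O(\sqrt n).
\end{equation}
Here $S_n\approx k$ means that $S_n$ lies in a suitable interval of fixed length at $k$, and $\asymp$ denotes equality up to constant factors. They asked what remains of \eqref{eq:classical} for Markov chains, and for walks with other scaling limits. Precise local theorems are available for independent steps attracted to a normal or stable law \citep{caravenna,vw}, and for steps driven by a finite Markov chain \citep{gll}. In these settings the path can be cut into pieces which are independent, or which become so once the state at the cut is given.

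No such cut exists when the steps have long memory. The standard model is a moving average $X_m=\sum_{k\ge0}a_k\xi_{m-k}$ of independent noise, with $a_k$ of order $k^{H-3/2}$. The walk $S_n=X_1+\dots+X_n$ then has size $n^H$, and its scaling limit is fractional Brownian motion of index $H$ \citep{davydov}. The rigorous results that we know of leave the endpoint free. \citet{molchan} proved that fractional Brownian motion stays above $-1$ until time $T$ with probability $T^{H-1+o(1)}$, and \citet{monch} recently obtained exact asymptotics when $H<1/2$. For walks with stationary steps, \citet{agp} found the exact order in certain cases with bounded steps; their estimates for Gaussian steps lose a factor of at least $\sqrt{\log n}$. Finer behaviour has been predicted in the physics literature. \citet{dy} argued that the first return time of fractional Brownian motion has a local law $n^{H-2}$, and \citet{zrm} that the density of surviving paths vanishes like $y^{(1-H)/H}$ at distance $y$ from the barrier. Bridges were studied by a perturbative expansion in \citet{dw}.

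We show that for these walks, \eqref{eq:classical} is replaced by
\begin{equation}\label{eq:new}
\p{S_i>0~\forall~0<i<n \mid S_n\approx k}\asymp \frac{k^{(1-H)/H}}{n^{2-2H}} \qquad\text{for } 1\le k=O(n^H).
\end{equation}
We also allow an arbitrary starting height of order at most $n^H$, and we deduce the local law $n^{H-2}$ up to constant factors. For $H>1/2$ our hypothesis on the noise is the one under which \eqref{eq:classical} holds. As far as we know, \eqref{eq:new} is new even for Gaussian steps. The right side becomes $k/n$ at $H=1/2$, but for other $H$ it differs from $k/n$ by a power of $n$ already at $k=1$.

The formula is easy to guess. A walk started at height $x$ first feels the barrier at time $x^{1/H}$, so it should survive until time $n$ with probability about $(x^{1/H}/n)^{1-H}$, and a bridge should pay such a price at each end. The difficulty is that the two ends, and the event which fixes $S_n$, all depend on the same noise. We keep the overall plan of \citet{abr}, which is to join two one-sided estimates by a local limit theorem, but we divide the noise rather than the path. There are three steps:
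\begin{enumerate}
\item use stationarity to estimate the mean of the positive part of the minimum, in a way that tolerates a linear drift;
\item resample the noise near an endpoint, at a random scale, to obtain one-sided estimates which involve only the noise near that endpoint;
\item use the noise in the remote past, which acts smoothly on the whole path, to lift the walk over the barrier and to place its endpoint.
\end{enumerate}
The identity behind the first step is of the kind used in ballot theorems for stationary processes \citep{kallenberg}; its application to survival probabilities is due to \citet{agp}. The second step is in the spirit of the separation arguments of percolation theory \citep{kesten}.

\subsection*{Outline}
Section \ref{sec:general} contains the precise form of \eqref{eq:new}, two corollaries, and their proofs. Section \ref{sec:counter} gives examples in which a hypothesis and the conclusion both fail. Section \ref{sec:conclusion} lists some questions that we leave open.

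\section{A ballot theorem for moving averages}\label{sec:general}

In this section $H\in(0,1)$ is different from $1/2$. We fix real numbers $(a_k)_{k\ge0}$ and independent, identically distributed random variables $(\xi_j)_{j\in\Z}$, and assume the following.
\begin{itemize}
\item[(A)] $a_k\sim b\,k^{H-3/2}$ for some $b\ne0$, and $a_{k+1}-a_k=O(k^{H-5/2})$. If $H<1/2$, then also $\sum_k a_k=0$.
\item[(M)] $\e\xi_0=0$ and $0<\e\xi_0^2<\infty$. If $H<1/2$, then also $\e|\xi_0|^p<\infty$ for some $p>1/H$.
\end{itemize}
Condition (A) holds for the stationary, invertible fractional ARIMA models of \citet{hosking} with nonzero memory parameter. Put $X_m=\sum_{k\ge0}a_k\xi_{m-k}$, and define $(S_m)_{m\in\Z}$ by $S_0=0$ and $S_m-S_{m-1}=X_m$. For $\ell>0$ and $x,y\in\R$, let
\[
\cB_n(x,y)=\{x+S_i>0~\forall~0<i<n,\ \ y\le x+S_n\le y+\ell\},\qquad h(x)=(1+x^+)^{(1-H)/H}.
\]

\begin{thm}\label{thm:main}
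There is $\epsilon_0>0$ with the following property. For any $\ell,K>0$ there are $C$ and $n_0$ such that for all $n\ge n_0$ and all $x,y\in\R$,
\[
\p{\cB_n(x,y)}\le C\,\frac{h(x)h(y)}{n^{2-H}},
\]
and for all $n\ge n_0$ and $x,y\in[-\epsilon_0,Kn^H]$,
\[
\p{\cB_n(x,y)}\ge \frac1C\,\frac{h(x)h(y)}{n^{2-H}}.
\]
Uniformly in the latter range,
\begin{equation}\label{eq:cond}
\p{x+S_i>0~\forall~0<i<n\mid y\le x+S_n\le y+\ell}\asymp\frac{h(x)h(y)}{n^{2-2H}}.
\end{equation}
\end{thm}

There is no lattice condition: every $\ell>0$ is allowed, even if $\xi_0=\pm1$. Taking $x=0$ gives \eqref{eq:new}.

\begin{cor}\label{cor:passage}
Let $\tau_x=\min\{m\ge1:x+S_m\le0\}$ and fix $K>0$. Uniformly over large $n$ and $0\le x\le Kn^H$,
\[
\p{\tau_x=n}\asymp h(x)\,n^{H-2}.
\]
\end{cor}

\begin{cor}\label{cor:fbm}
Let $W$ be a standard fractional Brownian motion of index $H$. Uniformly over $x,y\in(0,1]$,
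\[
\p{x+W_t>0~\forall~t\in[0,1]\mid x+W_1=y}\asymp(xy)^{(1-H)/H}.
\]
\end{cor}

\subsection{Four preliminary lemmas}

By rescaling we may assume that $b=1$ and $\e\xi_0^2=1$. We write $c,C$ for positive constants which may change from line to line. Set $p=2$ if $H>1/2$, so that $p\ge2$ and $pH>1$ in all cases, and let
\[
d=H-1/2,\qquad \kappa=\min\{H,1/2\}.
\]
By (M) we can fix $\gamma$ with
\begin{equation}\label{eq:gamma}
(1-H)/\kappa<\gamma<p-1.
\end{equation}
Let $a_k=0$ for $k<0$ and $A_k=\sum_{i\le k}a_i$, so that $A_k\sim k^d/d$ as $k\to\infty$. The noise in a set $J\subseteq\Z$ contributes
\[
X^J_m=\sum_{j\in J}a_{m-j}\xi_j,\qquad S^J_m=\sum_{j\in J}(A_{m-j}-A_{-j})\xi_j
\]
to the steps and to the walk. Disjoint sets make independent contributions. We will follow the walk both forwards and backwards in time, and a statement containing $\pm$ is asserted for each choice of sign. Intervals of indices are intervals of integers.

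Splitting the sum at $j=2m$ shows that $\sum_j(A_{j+m}-A_j)^2\le Cm^{2H}$ for $m\geq1$. The Marcinkiewicz--Zygmund inequality therefore gives $\|S^J_m-S^J_{m'}\|_p\le C|m-m'|^H$. As $pH>1$, dyadic chaining yields, uniformly in $J$,
\begin{equation}\label{eq:max}
\Big\|\max_{|m|\le n}|S^J_m|\Big\|_p\le C\sum_{2^i\le 2n}(n/2^i)^{1/p}\,2^{iH}\le Cn^H.
\end{equation}
For a finite interval $B$ and a real sequence $z$, let $M_B(z)$ be the maximum of $|\sum_{j\in B'}z_j|$ over subintervals $B'$ of $B$. Summation by parts and (A) give
\begin{equation}\label{eq:abel}
\Big|\sum_{j\in B}a_{m-j}z_j\Big|\le C\,M_B(z)\,(m-\max B)^{H-3/2}\qquad\text{for }m>\max B.
\end{equation}
The sum vanishes for $m<\min B$. We write $M_B=M_B(\xi)$, and note that $\|M_B\|_p\le C|B|^{1/2}$ by Doob's inequality.

We now divide the noise into shells. For $k\ge0$ let $J_k=[-2^k,2^k]$, and let $I_0=J_0$ and $I_k=J_k\setminus J_{k-1}$. Define
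\[
q_k=2^{k(H-1)},\qquad w^+_k(m)=2^{kH}\max\{1,m2^{-k}\}^{d^+},\qquad w_k^-(m)=2^{kH},
\]
where $d^+=\max\{d,0\}$. Observe that $w^\pm_{k+1}\ge2^\kappa w^\pm_k$.

\begin{lem}\label{lem:shell}
There are random variables $\eta_k\ge1$, with $\eta_k$ determined by the noise in $I_k$ and $\sup_k\e\eta_k^p<\infty$, such that
\begin{itemize}
\item[(i)] $|S^{I_k}_{\pm m}|\le\eta_kw_k^\pm(m)$ for all $m\ge1$;
\item[(ii)] $|S^{I_k}_{\pm m}|\le\eta_kq_km$ for $1\le m\le2^{k-2}$;
\item[(iii)] $|X^{I_k}_m|\le\eta_k2^{k/2}m^{H-3/2}$ for $m\ge2^{k+1}$.
\end{itemize}
\end{lem}

\begin{proof}
For an interval $B\subseteq J_k$ put $\zeta(B)=2^{-k/2}M_B+2^{-kH}\max_{|m|\le2^{k+1}}|S^B_m|$. These variables are bounded in $L^p$. By \eqref{eq:abel}, $|X_m^B|\le C\zeta(B)2^{k/2}m^{H-3/2}$ for $m\ge2^{k+1}$, while $X^B_m=0$ for $m<-2^k$. Summing over $m$ gives
\begin{equation}\label{eq:zeta}
|S^B_{\pm m}|\le C\zeta(B)\,w_k^\pm(m)\qquad\text{for all }m\ge1.
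\end{equation}
Let $\eta_k=1+C'\sum\zeta(B)$, where the sum is over the one or two intervals that make up $I_k$ and $C'$ is large. Then (i) and (iii) hold. If $k\geq2$ and $|m|\le2^{k-2}$, then $m$ lies to the left of one of these intervals and at least $2^{k-2}$ to the right of the other. So \eqref{eq:abel} gives $|X_m^{I_k}|\le\eta_kq_k$, which implies (ii).
\end{proof}

We measure the noise inside and outside $J_k$ by
\[
U_k=\sum_{i\le k}2^{-\kappa(k-i)}\eta_i,\qquad V_k=\sum_{i>k}2^{-(1-H)(i-k)}\eta_i.
\]
Both are bounded in $L^p$ uniformly in $k$, and $U_k\ge\eta_k\ge1$. Lemma \ref{lem:shell} shows that
\begin{align}
|S^{J_k}_{\pm m}|&\le U_kw_k^\pm(m) &&\text{for } m\ge1,\label{eq:inner}\\
\sum_{i>k}|S^{I_i}_{\pm m}|&\le V_kq_km &&\text{for }1\le m\le2^{k-1}.\label{eq:outer}
\end{align}

Next we show that a block of noise can be made to push the walk. For a finite interval $B$ and $\Lambda\in\R$, let $\cT(B,\Lambda)$ be the event that $M_B(z)\le|B|^{1/2}$ for the sequence $z_j=\xi_j-\Lambda|B|^{-1/2}$. By Donsker's theorem, $\p{\cT(B,\Lambda)}\ge c(\Lambda)>0$ once $|B|$ is large in terms of $\Lambda$. On this event, \eqref{eq:abel} gives
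\begin{equation}\label{eq:steer}
\Big|X^B_m-\Lambda|B|^{-1/2}\sum_{j\in B}a_{m-j}\Big|\le C|B|^{1/2}(m-\max B)^{H-3/2}\qquad\text{for }m>\max B,
\end{equation}
where $C$ does not depend on $\Lambda$.

\begin{lem}\label{lem:push}
For every $L>0$ there are $k_0$ and $c>0$ such that for all $k\ge k_0$,
\[
\p{S^{J_k}_{\pm m}\ge Lw_k^\pm(m)~\forall~m\ge2^k}\ge c.
\]
\end{lem}

\begin{proof}
Let $r=2^k$ and $B=(-r,-r/2]$. By \eqref{eq:zeta}, with probability at least $1/2$ we have $|S^{J_k\setminus B}_{\pm m}|\le Cw_k^\pm(m)$ for all $m\geq1$. By independence it is enough to prove the claim, for every $L$, with $S^B$ in place of $S^{J_k}$.

For $m\ge r$ we have $S^B_{-m}=-\sum_{j\in B}A_{-j}\xi_j$. The coefficients all have absolute value of order $r^d$, so the central limit theorem settles the backward direction. For the forward direction, \eqref{eq:steer} shows that on $\cT(B,\Lambda)$, with $\Lambda>0$,
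\[
X_i^B\ge(c\Lambda-C)\,r^{1/2}(r+i)^{d-1}\qquad\text{for all }i\ge1.
\]
Since $r^{1/2}\sum_{i=1}^m(r+i)^{d-1}\ge cw_k^+(m)$ for $m\ge r$, it suffices to take $\Lambda$ large.
\end{proof}

The third lemma is a local limit theorem for the contribution of the remote past. Its proof uses the smoothing method of \citet{stone}; for unconditioned local limit theorems for moving averages, see also \citet{fps}. For $i\ge1$ let
\[
B_i=(-(i+1)n,-in].
\]

\begin{lem}\label{lem:llt}
Fix $\ell,K'>0$. There are $C,c,L'>0$ such that for all large $n$:
\begin{itemize}
\item[(i)] $\p{z\le S_n^{B_i}\le z+\ell}\le Cn^{-H}$ for all $z\in\R$ and $i=1,2$;
\item[(ii)] for all $z$ with $|z|\le K'n^H$,
\[
\p{z\le S_n^{B_1\cup B_2}\le z+\ell,\ \max_{1\le m\le n}|X_m^{B_1\cup B_2}|\le L'n^{H-1}}\ge cn^{-H};
\]
\item[(iii)] $\p{z\le S_n\le z+\ell}$ is at most $Cn^{-H}$ for all $z$, and at least $cn^{-H}$ for $|z|\le K'n^H$.
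\end{itemize}
\end{lem}

\begin{proof}
Let $B$ be $B_1$, $B_2$ or $B_1\cup B_2$, and write $S_n^B=\sum_{j\in B}c_j\xi_j$. For large $n$, uniformly in $j\in B$,
\[
c_j=\sum_{i=1}^na_{i-j}\asymp n^d,\qquad c_j-c_{j-1}=a_{1-j}-a_{n+1-j}\asymp n^{d-1}.
\]
In particular $\sigma_n^2=\sum_{j\in B} c_j^2\asymp n^{2H}$. Let $\psi$ be the characteristic function of $S_n^B$. For a small fixed $\delta>0$ we have $|\psi(\theta)|\le\exp(-\theta^2\sigma_n^2/4)$ whenever $|\theta|\le\delta n^{-d}$. If $d<0$, this range eventually contains any given interval $[-\Theta,\Theta]$.

Suppose that $d>0$ and $\delta n^{-d}\le|\theta|\le\Theta$. With $\xi^*=\xi_0-\xi_1$,
\[
|\psi(\theta)|^2\le\exp\Big(-\e\sum_{j\in B}(1-\cos(\theta c_j\xi^*))\Big).
\]
Fix a compact subset of $\R\setminus\{0\}$ which contains $\xi^*$ with positive probability. For $u$ in this set, the points $\theta c_ju$ are monotone in $j$. Their gaps are all of order $|\theta|n^{d-1}=o(1)$, and they sweep out an interval of length at least $c\delta$. The average of $1-\cos$ over any such interval is bounded below, so comparison with an integral gives $\sum_j(1-\cos(\theta c_ju))\ge cn$. Hence $|\psi(\theta)|\le e^{-cn}$.

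These bounds and the central limit theorem imply that, for each $\Theta$,
\[
\int_{|u|\le\Theta\sigma_n}\big|\psi(u/\sigma_n)-e^{-u^2/2}\big|\,du\to0.
\]
Let $\varphi$ be the standard normal density. By Fourier inversion, $\sigma_n\e g(S_n^B-z)-\varphi(z/\sigma_n)\int g\to0$ uniformly in $z$, for every continuous integrable $g$ whose Fourier transform has compact support. The indicator of an interval lies between two such functions whose integrals are arbitrarily close. Therefore
\[
\sup_z\big|\sigma_n\p{z\le S_n^B\le z+\ell}-\ell\varphi(z/\sigma_n)\big|\to0.
\]
This proves (i), and it proves (ii) without the bound on the steps. By (i) and independence, for $i=1,2$,
\[
\p{z\le S_n^{B_1\cup B_2}\le z+\ell,\ M_{B_i}>t\sqrt n}\le Ct^{-2}n^{-H}.
\]
Taking $t$ large and applying \eqref{eq:abel} gives (ii). Finally, $S_n-S_n^{B_1\cup B_2}$ is independent of $S_n^{B_1\cup B_2}$ and is at most $Cn^H$ in absolute value with probability at least $1/2$. So (iii) follows from (i) and (ii), the latter with a larger $K'$.
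\end{proof}

The last lemma is the way in which stationarity determines the exponent.

\begin{lem}\label{lem:stat}
Let $(Y_i)_{i\ge0}$ be integrable with $Y_0=0$ and stationary increments, and let $g_N=\e(\min_{1\le i\le N}Y_i)^+$. Then $g_N$ is nonincreasing and
\[
g_1+\dots+g_N=\E{Y_N-\min_{0\le i\le N}Y_i}.
\]
In particular, for integers $1\le r\le n$ and all $v\ge0$,
\begin{equation}\label{eq:statupper}
\e\Big(\min_{1\le i\le n/r}(S_{\pm ri}+vri)\Big)^+\le Cr\,(n^{H-1}+v).
\end{equation}
\end{lem}

\begin{proof}
We have $(\min_{1\le i\le N}Y_i)^+=\min_{1\le i\le N}Y_i-\min_{0\le i\le N}Y_i$. By stationarity, the first term on the right has mean $\e Y_1+\e\min_{0\le i\le N-1}Y_i$. The sum therefore telescopes. For \eqref{eq:statupper}, take $Y_i=S_{\pm ri}+vri$ and $N=\lfloor n/r\rfloor$. Then $Ng_N\le vrN+Cn^H$ by \eqref{eq:max}.
\end{proof}

\subsection{Staying positive at one end}

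We begin by bounding the chance of survival when the noise in $J_k$ has been replaced by the most helpful contribution of a given size.

\begin{lem}\label{lem:key}
There is $C$ such that for all $k\ge0$, $n\ge1$, $t\ge1$ and $v\ge0$,
\[
\p{S^{\Z\setminus J_k}_{\pm m}\ge-tw_k^\pm(m)-vm~\forall~2^k\le m\le n}\le C\,t^\gamma\,2^{k(1-H)}(n^{H-1}+v).
\]
\end{lem}

\begin{proof}
Call the event $D(k,t)$. Since $\kappa\gamma>1-H$ and $\gamma<p$, we can choose $L\ge1$ so large that for all $z\ge L$ and all $j$,
\begin{equation}\label{eq:lyap}
\e(2^{-\kappa}z+\eta_j)^\gamma\le z^\gamma\,(2^{-\kappa}+\|\eta_j\|_p/L)^\gamma\le2^{-(1-H)}z^\gamma.
\end{equation}
Let $k_0$ be given by Lemma \ref{lem:push} for $L+1$. We first claim that
\begin{equation}\label{eq:fixedL}
\p{D(k,L)}\le C\,2^{k(1-H)}(n^{H-1}+v)\qquad\text{for }k\ge k_0.
\end{equation}
This is trivial if $r=2^k$ exceeds $n$. Otherwise, intersect $D(k,L)$ with the event of Lemma \ref{lem:push}, which is independent of it and has probability at least $c$. On the intersection, $S_{\pm m}+vm\ge r^H$ for all $r\le m\le n$. Now \eqref{eq:statupper} and Markov's inequality give \eqref{eq:fixedL}.

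For general $k$ and $t$, we enlarge $J_k$ until the help it provides is of ordinary size. Define $Z_0=t$ and $Z_i=2^{-\kappa}Z_{i-1}+\eta_{k+i}$. By Lemma \ref{lem:shell} (i) and induction,
\[
tw_k^\pm(m)+\big|S^{J_{k+i}\setminus J_k}_{\pm m}\big|\le Z_i\,w^\pm_{k+i}(m)\qquad\text{for all }m\ge1.
\]
Let $T=\min\{i\ge k_0:Z_i\le L\}$. By \eqref{eq:lyap}, $2^{(1-H)(i\wedge T)}Z_{i\wedge T}^\gamma$ is a supermartingale for $i\ge k_0$. Since $Z_i\ge1$, it follows that $T$ is almost surely finite and
\[
\e\,2^{(1-H)T}\le2^{(1-H)k_0}\,\e Z_{k_0}^\gamma\le Ct^\gamma.
\]
On $\{T=i\}$ the event $D(k,t)$ implies $D(k+i,L)$. The latter is independent of $\{T=i\}$, which is determined by the noise in $J_{k+i}$. Applying \eqref{eq:fixedL} and summing over $i$ completes the proof.
\end{proof}

\begin{prop}\label{prop:one}
For all $n\ge1$, $x\in\R$ and $v\ge0$,
\begin{equation}\label{eq:oneupper}
\p{x+S_{\pm m}+vm>0~\forall~1\le m\le n}\le Ch(x)(n^{H-1}+v).
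\end{equation}
There is $\epsilon_0\in(0,1)$ such that, for any fixed $K$, all $n\geq1$ and all $-\epsilon_0\le x\le Kn^H$,
\begin{equation}\label{eq:onelower}
\p{x+S_{\pm m}>0~\forall~1\le m\le n}\ge ch(x)n^{H-1}.
\end{equation}
\end{prop}

\begin{proof}
For \eqref{eq:oneupper} we may assume that $x\ge0$. Choose $k$ with $2^{kH}\le1+x<2^{(k+1)H}$. By \eqref{eq:inner}, the event implies the event of Lemma \ref{lem:key} with $t=2+U_k$. Condition on the noise in $J_k$ and use $\e(2+U_k)^\gamma\le C$.

For \eqref{eq:onelower} we may assume by monotonicity that $K=1$. Let $r=2^k\le n$ and $N=\lfloor n/r\rfloor$. We apply Lemma \ref{lem:stat} to the centred sequence
\[
Y_i=\min_{ir\le m<(i+1)r}S_{\pm m}-\min_{0\le m<r}S_{\pm m}.
\]
Put $\mu(t)=-\e\min_{0\le m<t}S_{\pm m}$. Then $\mu(t)\le Ct^H$ by \eqref{eq:max}. Also $\mu(t)\ge\frac12\e|S_{t-1}|\ge ct^H$ for large $t$, by the upper bound in Lemma \ref{lem:llt} (iii). So for a large fixed integer $Q$,
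\[
QNg_N\ge\sum_{N<i\le QN}g_i=\mu((QN+1)r)-\mu((N+1)r)\ge(Nr)^H.
\]
Thus $G=(\min_{1\le i\le N}Y_i)^+$ satisfies
\begin{equation}\label{eq:EG}
\e G\ge c\,r^H(r/n)^{1-H}.
\end{equation}
Let $\Gamma=\max_{0\le m\le r}|S_{\pm m}|$. Then $G\le2\Gamma$, and on $\{G>0\}$ we have $S_{\pm m}\ge-\Gamma$ for all $0\le m\le n$.

We show that large values of $\Gamma$ contribute little to \eqref{eq:EG}. Let $\delta=p-1-\gamma>0$, and fix $\beta<1-H$ with $\beta(1+\delta)>1-H$. By \eqref{eq:inner} and \eqref{eq:outer}, applied with $k+1$ in place of $k$,
\[
\Gamma\le Cr^H\sum_{i>k}2^{-(1-H)(i-k)}U_i.
\]
Since $\beta<1-H$, there is a constant $C_1$ such that, almost surely, some $i>k$ satisfies
\[
\Gamma\le C_1r^H2^{-\beta(i-k)}U_i.
\]
For this $i$, if $G>0$ then $S^{\Z\setminus J_i}_{\pm m}\ge-(C_1+1)U_iw_i^\pm(m)$ for $1\le m\le n$. By Lemma \ref{lem:key}, the last event has conditional probability at most $CU_i^\gamma(2^i/n)^{1-H}$ given the noise in $J_i$. Summing over the possible values of $i$, we get
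\begin{align*}
\E{G;\Gamma>Lr^H}&\le Cr^H\Big(\frac rn\Big)^{1-H}\sum_{j\ge1}2^{(1-H-\beta)j}\,\E{U_{k+j}^{1+\gamma};U_{k+j}>L2^{\beta j}/C_1}\\
&\le Cr^H\Big(\frac rn\Big)^{1-H}L^{-\delta}\sum_{j\ge1}2^{(1-H-\beta(1+\delta))j}.
\end{align*}
The series converges. Fix $L\ge1$ so that this bound is at most half of the right side of \eqref{eq:EG}. Since $G\le2\Gamma$,
\[
\p{G>0,\ \Gamma\le Lr^H}\ge c\,(r/n)^{1-H}.
\]
If $L<x\le n^H$, we obtain \eqref{eq:onelower} by taking $r$ to be the largest power of two with $Lr^H<x$.

For smaller $x$ take $r=1$, so that $G=(\min_{1\le m\le n}S_{\pm m})^+$. By \eqref{eq:oneupper}, $\E{G;G\le\epsilon_0}\le C\epsilon_0n^{H-1}$. For small $\epsilon_0$ it follows that $\E{G;G>\epsilon_0,\Gamma\le L}\ge cn^{H-1}$, and hence $\p{G>\epsilon_0}\ge cn^{H-1}$. This proves \eqref{eq:onelower} for $-\epsilon_0\le x\le L$.
\end{proof}

To join the two ends we need these estimates for events that ignore distant noise. For $s\ge0$, $x\in\R$ and $v\ge0$, define
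\[
F_s^\pm(x,v)=\big\{x+S^{J_s}_{\pm m}+vq_sm>0~\forall~1\le m\le2^{s-1}\big\}.
\]
This event is determined by the noise in $J_s$, and it increases with $x$ and $v$.

\begin{lem}\label{lem:window}
Fix $K>0$. There are $C,c,L>0$ such that for all $s\ge1$ and $v\geq0$:
\begin{itemize}
\item[(i)] $\p{F_s^\pm(x,v)}\le\E{U_s;F_s^\pm(x,v)}\le C(1+v)h(x)q_s$ for all $x\in\R$;
\item[(ii)] $\sum_{y=0}^\infty\p{F_s^\pm(-y,v)}\le C(1+v)q_s$;
\item[(iii)] $\p{F_s^\pm(x,L),\ U_s\le L}\ge ch(x)q_s$ for $-\epsilon_0\le x\le K2^{sH}$.
\end{itemize}
\end{lem}

\begin{proof}
We omit the sign on $F$. Choose $v_0$ with $\p{V_s\le v_0}\ge1/2$ for all $s$. Since $V_s$ is independent of $F_s(x,v)$, \eqref{eq:outer} gives
\[
\p{F_s(x,v)}\le2\,\p{x+\min_{1\le m\le2^{s-1}}\big(S_{\pm m}+(v+v_0)q_sm\big)>0}.
\]
By \eqref{eq:oneupper},
\begin{equation}\label{eq:Fupper}
\p{F_s(x,v)}\le C(1+v)h(x)q_s,
\end{equation}
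and this is also true for $s=0$. For any random variable $Y$ we have $\sum_{y\ge0}\p{Y>y}\le\p{Y>0}+\e Y^+$. So (ii) follows from \eqref{eq:oneupper} and from \eqref{eq:statupper} with $r=1$.

For (i), let $1\le k\le s$. By \eqref{eq:outer}, $F_s(x,v)$ implies $F_{k-1}(x,v+V_{k-1})$. We condition on the noise outside $J_{k-1}$ and apply \eqref{eq:Fupper}. Since $V_{k-1}\le\eta_k+V_k$ and $V_k$ is independent of $\eta_k$, for $u\ge1$ we get
\begin{align*}
\E{\eta_k;\eta_k>u,\ F_s(x,v)}&\le C(1+v)h(x)q_k\,\E{\eta_k^2;\eta_k>u}\\
&\le C(1+v)h(x)q_s\,2^{(1-H)(s-k)}u^{2-p}.
\end{align*}
The same bound holds for $k=0$, on discarding the event $F_s(x,v)$. Let $\kappa'=(1-H)/\gamma$. By \eqref{eq:gamma}, $\kappa'<\kappa$ and $\kappa'(p-1)>1-H$. Now
\[
U_s\le C+\sum_{k=0}^s2^{-\kappa(s-k)}\eta_k\,\mathbf 1_{\{\eta_k>2^{\kappa'(s-k)}\}}.
\]
The expectation of the sum on $F_s(x,v)$ is at most
\[
C(1+v)h(x)q_s\sum_{j\ge0}2^{(1-H-\kappa-\kappa'(p-2))j},
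\]
and the series converges. Together with \eqref{eq:Fupper}, this proves (i).

For (iii), note that the event in \eqref{eq:onelower}, with $n=2^{s-1}$, implies $F_s(x,V_s)$. By \eqref{eq:Fupper}, for $L_1\ge1$,
\[
\p{F_s(x,V_s),\ V_s>L_1}\le Ch(x)q_s\,\E{1+V_s;V_s>L_1}\le Ch(x)q_s/L_1.
\]
So $\p{F_s(x,L_1)}\ge ch(x)q_s$ for a large fixed $L_1$. By (i) and Markov's inequality, at most half of this lower bound is lost by also requiring $U_s\le L$, provided $L\ge L_1$ is large enough.
\end{proof}

\subsection{Joining the two ends}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $n$ be large. Choose $s$ with $n/8<2^s\le n/4$ and put $N=2^{s-1}$. Then $n^{H-1}\le q_s\le8n^{H-1}$. We partition $\Z$ into
\[
J=J_s,\qquad J'=n+J_s,\qquad B_1,\ B_2,\ B_3,\ B_4,
\]
and the remaining set $R$. A tilde marks a quantity computed from the shifted noise $(\xi_{n+j})_{j\in\Z}$. Thus $\tilde S_{-m}=S_{n-m}-S_n$, while $\tilde U_s$ and $\tilde F_s^-(y,v)$ are determined by the noise in $J'$.

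We first record how each part acts on the walk. By \eqref{eq:inner},
\begin{equation}\label{eq:heights}
|S^J_m|\le U_sn^H\quad\text{and}\quad|S_m^{J'}|\le2\tilde U_sn^H\qquad\text{for }0\le m\le n.
\end{equation}
The noise in $J'$ does not affect the first $N$ steps. The effect of $J$ on the last $N$ steps is controlled by Lemma \ref{lem:shell} (iii):
\begin{equation}\label{eq:cross}
|X_m^J|\le C_2U_sn^{H-1}\qquad\text{for }n-N<m\le n.
\end{equation}
For $D\in\{R,B_1,\dots,B_4\}$, let $\Delta(D)$ be the least number such that
\[
|S^D_m|\le\Delta(D)n^H\ \text{ for }0\le m\le n,\qquad|X^D_m|\le\Delta(D)n^{H-1}\ \text{ for }m\in[1,N]\cup(n-N,n].
\]
Then $\e\Delta(D)^2\le C$. Indeed, the first requirement is handled by \eqref{eq:max}. For the second, each relevant $m$ lies either to the left of, or at least $N$ to the right of, each interval making up $D$. We apply \eqref{eq:abel} to each bounded interval. The interval $(-\infty,-5n]$ is cut into pieces of lengths $5n2^i$, $i\ge0$, whose contributions have $L^2$ norms at most $C(2^in)^{H-1}$. The interval to the right of $J'$ contributes nothing.

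\medskip\noindent\emph{The upper bound.}
Let $\Delta=\Delta(R)+\sum_{i=1}^4\Delta(B_i)$. Considering the first $N$ and the last $N$ steps, we see that $\cB_n(x,y)$ implies both
\[
F_s^+(x,\Delta)\qquad\text{and}\qquad\tilde F_s^-(y+\ell,\Delta+C_2U_s).
\]
For $i=1,2$ put $\Delta_i=2(\Delta-\Delta(B_i))$, which does not depend on the noise in $B_i$, $J$ or $J'$. For at least one $i$ we have $\Delta\le\Delta_i$. With $\Delta_i$ in place of $\Delta$, the two events above do not depend on the noise in $B_i$. We can therefore integrate over that noise first, using Lemma \ref{lem:llt} (i) for the event $\{y\le x+S_n\le y+\ell\}$. Next we integrate over the noise in $J'$. Writing $P(y,v)=\p{F_s^-(y,v)}$, we obtain
\begin{equation}\label{eq:glue}
\p{\cB_n(x,y)}\le Cn^{-H}\sum_{i=1}^2\E{P(y+\ell,\Delta_i+C_2U_s);\ F_s^+(x,\Delta_i)}.
\end{equation}
By Lemma \ref{lem:window} (i), $P(y+\ell,\Delta_i+C_2U_s)\le C(1+\Delta_i)U_s\,h(y)q_s$. The same lemma, applied conditionally on $\Delta_i$, gives
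\begin{equation}\label{eq:second}
\E{(1+\Delta_i)U_s;\ F_s^+(x,\Delta_i)}\le Ch(x)q_s\,\e(1+\Delta_i)^2\le Ch(x)q_s.
\end{equation}
Hence $\p{\cB_n(x,y)}\le Ch(x)h(y)n^{-H}q_s^2$, which is the required bound.

\medskip\noindent\emph{The lower bound.}
Let $x,y\in[-\epsilon_0,Kn^H]$. By Lemma \ref{lem:window} (iii) and independence, for a large fixed $L$ the event
\[
\cG=F_s^+(x,L)\cap\tilde F_s^-(y,L)\cap\{U_s\le L,\ \tilde U_s\le L,\ \Delta(R)\le L\}
\]
has probability at least $ch(x)h(y)n^{2H-2}$. We will use $B_3$ and $B_4$ to add a tall arch to the path, and $B_1$ and $B_2$ to place its endpoint.

For $t\in[0,1]$ let $f_i(t)=\int_i^{i+1}(t+u)^{d-1}\,du$. By (A), uniformly in $1\le m\le n$,
\[
n^{-1/2}\sum_{j\in B_i}a_{m-j}=n^{H-1}\big(f_i(m/n)+o(1)\big).
\]
The logarithmic derivatives satisfy $-f_3'/f_3>(1-d)/(t+4)>-f_4'/f_4$, so $f_3/f_4$ is strictly decreasing. Choose $\lambda>0$ such that $f=f_3-\lambda f_4$ has integral zero over $[0,1]$. Then $f$ changes sign exactly once, and $f(0)>0>f(1)$. Thus $\Phi(t)=\int_0^tf$ satisfies, for some $c_0>0$,
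\[
\Phi(0)=\Phi(1)=0,\qquad\Phi(t)\ge c_0\min\{t,1-t\}.
\]
Let $\Lambda>0$ be a constant to be chosen, and let $\cT=\cT(B_3,\Lambda)\cap\cT(B_4,-\lambda\Lambda)$. This event is independent of $\cG$. If $n$ is large in terms of $\Lambda$, then $\p{\cT}\ge c(\Lambda)>0$, and by \eqref{eq:steer}, on $\cT$,
\begin{equation}\label{eq:arch}
S_m^{B_3\cup B_4}=\Lambda n^H\Phi(m/n)+e_m,\qquad e_0=0,\quad|e_m-e_{m-1}|\le Cn^{H-1}\quad(1\le m\le n),
\end{equation}
with $C$ independent of $\Lambda$.

Since $\Phi(1)=0$, \eqref{eq:heights} and \eqref{eq:arch} show that on $\cG\cap\cT$ the number
\[
z=y-x-\big(S_n-S_n^{B_1\cup B_2}\big)
\]
satisfies $|z|\le K'n^H$, where $K'$ does not depend on $\Lambda$. Neither $z$ nor $\cG\cap\cT$ involves the noise in $B_1\cup B_2$. By Lemma \ref{lem:llt} (ii), with conditional probability at least $cn^{-H}$ we therefore also have
\begin{equation}\label{eq:land}
y\le x+S_n\le y+\ell\qquad\text{and}\qquad\max_{1\le m\le n}|X_m^{B_1\cup B_2}|\le L'n^{H-1},
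\end{equation}
where $L'$ does not depend on $\Lambda$.

Suppose that $\cG$, $\cT$ and \eqref{eq:land} all occur. We check that the walk stays positive. The constant $C_3$ below does not depend on $\Lambda$. For $1\le m\le N$, the event $F_s^+(x,L)$ gives $x+S_m^J>-Lq_sm$. Each of the other parts, apart from the arch, has steps of size $O(n^{H-1})$ in this range. So
\[
x+S_m\ge(c_0\Lambda-C_3)\,m\,n^{H-1}.
\]
For the same $m$, using $\tilde F_s^-(y,L)$, \eqref{eq:cross} and $\Phi(1)=0$,
\[
x+S_{n-m}\ge y+\tilde S_{-m}\ge(c_0\Lambda-C_3)\,m\,n^{H-1}.
\]
For $N\le m\le n-N$ we use \eqref{eq:heights} and $N\ge n/16$ to get
\[
x+S_m\ge(c_0\Lambda/16-C_3)\,n^H.
\]
Fix $\Lambda>16C_3/c_0$. Then $\cB_n(x,y)$ occurs, and so for all large $n$,
\[
\p{\cB_n(x,y)}\ge cn^{-H}\,\p{\cT}\,\p{\cG}\ge ch(x)h(y)n^{H-2}.
\]
Finally, \eqref{eq:cond} follows on dividing by the estimate in Lemma \ref{lem:llt} (iii).
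\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:passage}]
With $\ell=\epsilon_0$, the event $\cB_n(x,-\epsilon_0)$ implies $\tau_x=n$. This gives the lower bound. With $\ell=1$, the event $\{\tau_x=n\}$ is the union of the events $\cB_n(x,y)$ over $y=-1,-2,\dots$. Sum \eqref{eq:glue} over these $y$, and apply Lemma \ref{lem:window} (ii) and then \eqref{eq:second}. The result is $\p{\tau_x=n}\le Ch(x)n^{-H}q_s^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fbm}]
Take Gaussian noise, scaled so that $n^{-H}S_{\lfloor nt\rfloor}$ converges weakly to $W$ on $[0,1]$ \citep{davydov}. Condition on $yn^H\le xn^H+S_n\le yn^H+1$. By Gaussian regression on $S_n$, the process $x+n^{-H}S_{\lfloor nt\rfloor}$ then converges to the bridge
\[
W^{x,y}_t=W_t-\rho(t)W_1+x(1-\rho(t))+y\rho(t),\qquad\rho(t)=\tfrac12\big(1+t^{2H}-(1-t)^{2H}\big)\in[0,1].
\]
By \eqref{eq:cond} and the portmanteau theorem,
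\[
\p{\min W^{x,y}>0}\le C(xy)^{(1-H)/H},\qquad\p{\min W^{x,y}\ge0}\ge c(xy)^{(1-H)/H}.
\]
Since $W^{x,y}>W^{x/2,y/2}$ throughout $[0,1]$, the claim follows.
\end{proof}

\section{Counterexamples}\label{sec:counter}

In each example below the coefficients satisfy (A). We first show that the exponents $2$ and $1/H$ in (M) cannot be lowered, and then that \eqref{eq:cond} does not extend to all endpoints.

\subsection{Optimality of the moment hypotheses}

Suppose that $H>1/2$, and let $\xi_0$ be symmetric and $\alpha$-stable with $(3/2-H)^{-1}<\alpha<2$. Then $\sum|a_k|^\alpha<\infty$, so the walk is well defined. The variable $S_n^{B_1}$ is stable with scale of order $n^{d+1/\alpha}$. Hence
\[
\sup_z\p{z\le S_n\le z+\ell}=O(n^{-d-1/\alpha})=o(n^{-H}).
\]
At $x=y=n^H$ the lower bound in Theorem \ref{thm:main} has order $n^{-H}$, so it fails. Here $\alpha$ may be arbitrarily close to $2$.

Now suppose that $H<1/2$ and $a_0\ne0$. Fix $\alpha\in(2,1/H)$, and let $\xi_0$ be symmetric with $\p{\xi_0>t}\sim t^{-\alpha}$. This noise has finite variance. If the lower bound in Theorem \ref{thm:main} held, we could take $x=n^H$ and $\ell=1/2$ and sum over the integers $y\in[0,n^H]$, obtaining
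\begin{equation}\label{eq:false}
\liminf_{n\to\infty}\p{S_m>-n^H~\forall~0<m<n}>0.
\end{equation}
To see that this is false, fix $Q>0$ and let $t=(n/Q)^{1/\alpha}$, so that $t/n^H\to\infty$. Call $m\in(0,n)$ \emph{bad} if $a_0\xi_m<-2t$. A bad $m$ exists with probability tending to $1-e^{-cQ}$, where $c=(|a_0|/2)^\alpha$. The variable $S_m-a_0\xi_m$ is independent of $\xi_m$ and has variance $O(n^{2H})$. So the probability that some bad $m$ has $S_m-a_0\xi_m>t$ is $O(Qn^{2H}/t^2)=o(1)$. Outside this event, every bad $m$ has $S_m<-t$. The left side of \eqref{eq:false} is therefore at most $e^{-cQ}$ for every $Q$.

\subsection{Endpoints beyond the natural range}

Take $x=0$ and $y=Qn$ for a constant $Q>0$. The right side of \eqref{eq:cond} then has order $n^{(1-H)(1-2H)/H}$. For $H<1/2$ this tends to infinity, so \eqref{eq:cond} cannot hold. For $H>1/2$ it tends to zero, whereas the conditional probability need not.

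Indeed, let $H>1/2$, let the noise be Gaussian, and suppose that all $a_k\ge0$. Write $S_m=\beta_m+\rho_mS_n$ with $\rho_m=\E{S_mS_n}/\e S_n^2$. Then $(\beta_m)$ is independent of $S_n$, and $\e\beta_m^2\le Cm^{2H}$. Every noise variable makes a nonnegative contribution to $\E{S_mS_n}$, and those in $B_1$ contribute at least $cmn^{2H-1}$. So $\rho_m\ge cm/n$ for $1\le m\le n$ and large $n$. For every $z\ge Qn$,
\[
\p{S_m\le0\text{ for some }0<m<n\mid S_n=z}\le\sum_{m\ge1}\exp(-cQ^2m^{2-2H}),
\]
which is less than $1/2$ when $Q$ is large.

\section{Conclusion}\label{sec:conclusion}

Theorem \ref{thm:main} determines the ballot probability up to constant factors, and we have not shown that $n^{2-H}\p{\cB_n(x,y)}$ converges for fixed $x$ and $y$. We expect that it does, and that the limit is a function of $x$ times a function of $y$. Proving this would seem to require showing that the conditioned walk forgets its behaviour at small scales, for which our estimates are not enough. For $H<1/2$ we have also left open the borderline case in which only the moment of order $1/H$ is finite.

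Our lower bound relies on the ability of the remote past to bend the path. This is lost when $H=1/2$, so the method does not address the question of \citet{abr} about general Markov chains with finite variance. Finally, the linear dependence of the steps on the noise is used throughout. An election in which the $m$th vote is the sign of $X_m$ is perhaps the most natural model of long memory among voters. For symmetric noise and $H>1/2$, does \eqref{eq:new} describe the chance that the winner of such an election is always ahead?

\end{document}
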